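# Monopoles from calibrated submanifolds: the Donaldson–Segal gluing theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a regular Fueter section of a monopole moduli bundle over a compact coassociative or special Lagrangian submanifold is the large mass limit of $G_2$ or Calabi–Yau monopoles. The result holds in every charge and assumes no symmetry. In charge one, on asymptotically conical manifolds, the conditions on the calibrated submanifold are purely topological.

## 1. Introduction

A pair $(A,\Phi)$ of a connection and an adjoint Higgs field is a *$G_2$-monopole*, respectively a *Calabi–Yau monopole*, if
$$F_A\wedge\psi=*\nabla_A\Phi,\qquad\text{respectively}\qquad F_A\wedge\operatorname{Re}\Omega=*\nabla_A\Phi,\quad F_A\wedge\omega^2=0 .$$
Its *mass* is the limit of $|\Phi|$ at infinity. Donaldson and Segal [DS, §6.3] proposed that monopoles of large mass correspond to compact coassociative, respectively special Lagrangian, submanifolds carrying a Fueter section of a bundle of monopole moduli spaces.

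**Previous results.** The passage from monopoles to submanifolds is well developed. Fadel, Nagy and Oliveira [FNO] determined the asymptotics of monopoles on asymptotically conical (AC) manifolds. Concentration on calibrated cycles is studied by Parise–Pigati–Stern [PPS], Li [L1] and Fadel–Oliveira [FO]. When the cycle is smooth and a Chern class condition holds, Li [L2] extracts either a Fueter section or a multivalued harmonic form.

The converse passage is posed as a problem in [L2, Remark 4.9]. To my knowledge, the only known irreducible examples on AC manifolds are Oliveira's cohomogeneity one solutions on two Bryant–Salamon manifolds [O1] and on $T^*S^3$ [O2]. Walpuski [W] proved analogous gluing theorems for instantons. Badran [B] glued charge one solutions of the second order Yang–Mills–Higgs equations along nondegenerate minimal submanifolds. His hypotheses force the submanifold to be null-homologous over $\mathbb R$, hence not calibrated.

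**New results.** We prove the converse. The terms in the statement are defined in §2. The ambient manifold may be any complete torsion-free $G_2$-manifold or Calabi–Yau 3-fold with bounded geometry and uniformly at least cubic volume growth.

**Theorem A.** *Let $N$ be a compact coassociative or special Lagrangian submanifold. Let $(B,G)$ be a Dirac monopole of charge $k\ge1$ along $N$, and let $\mathfrak s$ be a smooth regular Fueter section of the associated bundle of framed charge $k$ monopoles. Then for every sufficiently large $m$ there is a smooth irreducible $SO(3)$ monopole $(A_m,\Phi_m)$ of mass $m$. As $m\to\infty$:*

1. *The pullback of $(A_m,\Phi_m/m)$ to the normal bundle by $x\mapsto\exp(x/m)$ converges in $C^\infty_{\rm loc}$ to a family of monopoles representing $\mathfrak s$.*
2. *Away from $N$, $(A_m,\Phi_m-m\mathbf 1)\to(B,G\mathbf 1)$ in $C^\infty_{\rm loc}$.*
3. *The zeros of $\Phi_m$ lie within distance $O(1/m)$ of $N$, and $m^{-1}|\nabla\Phi_m|^2\mathrm{vol}\rightharpoonup4\pi k\,\mathrm{vol}_N$.*

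On an AC manifold with radius function $\rho$, Proposition 2 constructs the Dirac monopole from topological data. The resulting monopoles satisfy $\nabla\Phi_m\in L^2$ and $|F_{A_m}|=O(\rho^{-2})$, the conditions at infinity used in [FNO, L1, L2].

**Theorem B.** *Let $N$ be a compact coassociative submanifold with $b_1(N)=0$ in an AC $G_2$-manifold, or a special Lagrangian rational homology sphere in an AC Calabi–Yau 3-fold. Suppose that $N$ is the oriented transverse zero set of a section of an oriented rank three bundle $E$. Then $E$ carries irreducible monopoles of every sufficiently large mass. Their Higgs fields vanish transversely along submanifolds converging smoothly to $N$, and conclusions 1–3 hold with $k=1$.*

The hypothesis on $E$ is forced by the conclusion. The coassociative need not be rigid or connected.

**Theorem C.**

*(a) For every $d\ge2$ there are AC Calabi–Yau 3-folds whose link has $b_2=2d-3$ and which contain $\binom d2$ special Lagrangian lens spaces, of various phases, to each of which Theorem B applies. Every lens space occurs.*

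*(b) If an AC Calabi–Yau 3-fold $Y$ contains a smooth del Pezzo surface $N$, then Theorem A applies to $\{0\}\times N\subset\mathbb R\times Y$ for every $k\ge1$.*

We do not prove that every large mass monopole arises from this construction, so we claim no equality of enumerative invariants.

**Method.** We alternate between a problem on the normal fibres and an abelian problem on the whole manifold. This solves the equation to arbitrary order in $1/m$ (§3). An $L^2$ estimate with a polynomial loss (§4) then gives an exact solution (§5). This general strategy is familiar from other adiabatic problems, such as [Fi].

## 2. The gluing data

### 2.1 Setting

Let $(X^7,\varphi,g)$ be connected, complete and torsion-free, with $\psi=*\varphi$. Assume that it has bounded geometry and that $\operatorname{vol}B(p,R)\ge cR^3$ for all $p$ and all $R\ge1$. Let $N\subset X$ be compact, embedded and coassociative. Its normal bundle $\pi:\nu\to N$ is oriented by $\varphi$. The charge $k\ge1$ may vary between components. Write $r=\operatorname{dist}(\cdot,N)$ and fix a tubular neighbourhood $T=\{r\le2r_0\}$.

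In the *Calabi–Yau case*, given a special Lagrangian $L\subset Y$, we take
$$X=S^1\times Y,\qquad N=S^1\times L,\qquad\varphi=dt\wedge\omega-\operatorname{Im}\Omega .$$
All bundles and Dirac monopoles are then pulled back from $Y$, and all sections are $S^1$-invariant. Calabi–Yau monopoles are the invariant $G_2$-monopoles with no $dt$ component. Put $W=\mathbb R\,dt$ in this case and $W=0$ otherwise.

By [LY], the heat kernel is at most $Ct^{-3/2}$ for $t\ge1$. Integrating $\langle e,\exp(-t\Delta)e\rangle$ in $t$, where $\Delta=d^*d$, gives the first of the following inequalities for $u\in C_c^\infty(X)$:
$$\Big|\int ue\Big|\le C(\|e\|_{L^1}+\|e\|_{L^2})\|du\|_{L^2},\qquad\int_T\frac{u^2}{r^2}\le C\int_X|du|^2. \tag{1}$$
The second follows from the first and Hardy's inequality on the normal fibres.

An $SO(3)$ bundle is an oriented Euclidean rank three bundle $E$, whose Lie bracket is the cross product. For a Hermitian line bundle $\mathcal L$, orient $\mathbb R\mathbf 1\oplus\mathcal L$ so that $[\mathbf 1,\cdot]=-i$ on $\mathcal L$. We call the two summands *diagonal* and *off-diagonal*.

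The spinor bundle is $S=\mathbb R\oplus TX$, with Clifford multiplication
$$\gamma(v)(\phi,a)=(\langle v,a\rangle,\ v\times a-\phi v).$$
Its Dirac operator satisfies $\mathscr D^2=\nabla^*\nabla$. For $\mathbb A=(A,\Phi)$ put
$$\mathbb F=(F_A,\nabla_A\Phi),\qquad\mathcal E(\mathbb A)=*(F_A\wedge\psi)-\nabla_A\Phi,\qquad D_{\mathbb A}=\mathscr D_A+\operatorname{ad}\Phi .$$
Then $D_{\mathbb A}^*=\mathscr D_A-\operatorname{ad}\Phi$, and
$$D_{\mathbb A}D_{\mathbb A}^*=\nabla^*\nabla-(\operatorname{ad}\Phi)^2+\sum_{\alpha<\beta}\gamma_\alpha\gamma_\beta\operatorname{ad}F_{\alpha\beta}-\sum_\alpha\gamma_\alpha\operatorname{ad}\nabla_\alpha\Phi. \tag{2}$$

We write $\{u,u'\}$ for any bilinear expression built from the Lie bracket and a $G_2$-equivariant map $S\otimes S\to S$. For $u=(\phi,a)\in\Gamma(S\otimes E)$ put $\mathbb A+u=(A+a,\Phi+\phi)$. Then $D_{\mathbb A+u}=D_{\mathbb A}+\{u,\cdot\}$, and $\mathcal E(\mathbb A+u)$ is the 1-form part of
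$$\mathcal E(\mathbb A)+D_{\mathbb A}u+Q(u,u),$$
where $Q$ is a symmetric expression of this type. Monopoles also satisfy the Yang–Mills–Higgs equations [L1, Lemma 2.1]:
$$\nabla^*\nabla\Phi=0,\qquad d_A^*F_A=[\nabla\Phi,\Phi]. \tag{3}$$

Along $N$ we have $S=S_+\oplus S_-$, where $S_+=\mathbb R\oplus\nu$ and $S_-=TN$. Extend this grading over $T$ by radial parallel transport. The grading involution lies in $G_2$, so **every expression $\{\cdot,\cdot\}$ respects the grading**. Indices $a$ are normal and indices $i,j$ are tangential.

### 2.2 Dirac monopoles

Write $u=O_c(r^\lambda)$ if $u$ remains $O(r^\lambda)$ on $T\setminus N$ after any number of derivatives along smooth vector fields tangent to $N$.

Let $H\to\nu\setminus0$ be the line bundle with fibre $x^\perp$ at $x$, with the connection projected from $\pi^*\nu$. A line bundle with connection $(\ell,b)$ on $N$ determines a connection $B_0$ on $H^k\otimes\pi^*\ell$.

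A *Dirac monopole of charge $k$* consists of a unitary connection $B$ on a line bundle $\mathcal L\to X\setminus N$, with curvature $-if$, and a function $G$, such that:

- $f\wedge\psi=*dG$.
- On $\{r\ge r_0\}$, $f$ and $G$ are bounded with all derivatives, and $G\to0$ at infinity.
- On $T\setminus N$, for some $(\ell,b)$, we have $\mathcal L\cong H^k\otimes\pi^*\ell$ and $(B,G)=(B_0,-k/r)+q$, where $q=q_0+O_c(r^{3/4})$ and $q_0\in\Gamma(N,S_+)$.

We call $(\ell,b)$ the *framing bundle*.

**Lemma 1.** *Let $e=O_c(r^{-9/8})$ be a section of $S$ supported in $\{r\le r_0\}$. Then $\mathscr Du=e$ has a solution $u=O_c(r^{-1/8})$ lying in $W^{j,2}(\{r\ge r_0\})$ for all $j$. It depends linearly and continuously on $e$. If $e=O_c(1)$, then $u=u_0+O_c(r^{3/4})$ with $u_0$ a smooth section over $N$.*

*Proof.* We have $e\in L^1\cap L^2$. By (1), Kato's inequality and the Riesz theorem, $\nabla^*\nabla\xi=e$ has a solution with $\nabla\xi\in L^2$. Put $u=\mathscr D\xi$. Elliptic regularity gives the bounds away from $N$.

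Near $N$, $u$ differs by a smooth section from $Pe$, where $P$ is a pseudodifferential parametrix of order $-1$. Commutators of $P$ with covariant derivatives again have order $-1$. Derivatives of $e$ along vector fields tangent to $N$ create no distributions supported on $N$, because such derivatives of a cutoff function of $r/\delta$ are bounded uniformly in $\delta$. So each iterated tangential derivative of $Pe$ is a sum of terms $P'e'$, where $P'$ has order $-1$ and $e'$ obeys the same bound as $e$.

The kernel of $P'$ is $O(\operatorname{dist}^{-6})$. Integrating along $N$ leaves the integral $\int_{\mathbb R^3}|z-z'|^{-2}|z'|^{-9/8}dz'=C|z|^{-1/8}$, which proves the first bound.

If $e=O_c(1)$, all these derivatives lie in $C^{0,3/4}$. Hence $u_0=u|_N$ is smooth, and the tangential derivatives of $u-u_0$ are in $C^{0,3/4}$ and vanish on $N$. ∎

**Proposition 2.** *Suppose $X$ (or $Y$) is AC, of dimension $n$. Every line bundle on the complement of $N$ with degree $2k$ on the normal spheres carries a Dirac monopole. At infinity, $dG\in L^2$ and $B=B_\infty+O(\rho^{-1-\delta})$ with derivatives, where $\delta>0$ and $B_\infty$ is a connection on the link.*

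*Proof.* By the Gysin sequence, $\mathcal L\cong H^k\otimes\pi^*\ell$ near $N$. Choose any connection $b$ on $\ell$, and choose $B_\infty$ with harmonic curvature $f_\infty$.

On the cone, $*(f_\infty\wedge\psi)$ is a harmonic 1-form. Its norm is subharmonic and homogeneous of degree $-2$. Since $\rho^{-2}$ is strictly superharmonic for $n>4$, this form vanishes.

Interpolate between $(B_0,-k/r)$ near $N$ and $(B_\infty,0)$ at infinity. The error is $O(\rho^{-2-\delta})$ at infinity for some $\delta\in(0,1)$. Near $N$ it is $O_c(1)$, by the local formula (6) below with $\epsilon=1$. Remove the error near $N$ by Lemma 1, absorbing the $S_-$ part of $u_0$ into $b$. Remove the rest by solving $\nabla^*\nabla\xi=-e$ and adding $\mathscr D\xi$. Here $\xi=O(\rho^{-\delta})$, using the decaying solution of $\Delta v=\rho^{-2-\delta}$ as a barrier.

The function $G$ is harmonic and decays, so $dG\in L^2$ at infinity. In the Calabi–Yau case, the $dt$ component of $B$ is bounded, decaying, and harmonic off $L$ by (3). It therefore vanishes. ∎

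### 2.3 Families of monopoles

Let $x$ be the fibre variable on $\nu$ and put $\langle x\rangle=(1+|x|^2)^{1/2}$. The normal connection splits derivatives into vertical and horizontal parts $\nabla^v,\nabla^h$. On $\nu$, the bundle $S$ carries the pullback of the direct sum connection on $\mathbb R\oplus\nu\oplus TN$.

Let $E^\nu\to\nu$ be an $SO(3)$ bundle identified with $\mathbb R\oplus(H^k\otimes\pi^*\ell)$ on $\{|x|\ge R_0\}$. Let $\sigma$ be $\mathbf 1$ multiplied by a cutoff that vanishes for $|x|\le R_0$ and equals $1$ for $|x|\ge2R_0$.

Let $\mathcal A^\lambda$ be the Fréchet space of sections $u$ such that, for every composition $Z$ of the operators $\nabla^h$ and $\langle x\rangle\nabla^v$,
$$Zu=O(\langle x\rangle^\lambda),\qquad Z[\sigma,u]=O(\langle x\rangle^{-j})\quad\text{for all }j .$$
Derivatives are taken with a connection equal to $B_0$ at infinity. Subscripts $\pm$ indicate values in $S_\pm\otimes E^\nu$.

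Diagonal elements commute, so $\{\mathcal A^\lambda,\mathcal A^{\lambda'}\}\subset\mathcal A^{-\infty}$. For the same reason, setting $|\xi|_\sigma^2=|[\sigma,\xi]|^2+\langle x\rangle^{-2}|\xi|^2$, every $u\in\mathcal A^\lambda$ satisfies
$$|[u,\xi]|\le C\langle x\rangle^\lambda|\xi|_\sigma,\qquad|\langle[u,\xi],\xi'\rangle|\le C\langle x\rangle^\lambda|\xi|_\sigma|\xi'|_\sigma. \tag{4}$$

A *monopole family* is a pair $\mathbb A^\nu=(A^\nu,\Phi^\nu)$ on $E^\nu$ with two properties:

- It solves the Bogomolny equation $\mathcal E_0:=*_3F-\nabla^v\Phi=0$ on every fibre.
- For $|x|\ge R_0$ it equals $\mathbb B_0+\alpha$, where $\mathbb B_0=(B_0,(1-k/|x|)\mathbf 1)$. The Higgs and vertical components of $\alpha$ lie in $\mathcal A^{-15/8}$, and its horizontal components lie in $\mathcal A^{-7/8}$.

For such a family define
$$D_0=\sum\gamma_a\nabla_a+\operatorname{ad}\Phi^\nu,\qquad D_1=\sum\gamma_i\nabla_i,\qquad\Box=(\nabla^v)^*\nabla^v-(\operatorname{ad}\Phi^\nu)^2 .$$
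The operator $D_0$ preserves the grading, $D_1$ reverses it, and $\gamma_iD_0=-D_0^*\gamma_i$. For an oriented normal frame, $\gamma_1\gamma_2=\pm\gamma_3$ on $S_\pm$. The Bogomolny equation therefore gives
$$D_0D_0^*=\Box\ \text{ on }S_+,\qquad D_0^*D_0=\Box\ \text{ on }S_- .$$
Let $\mathcal K$ and $\mathcal K'$ be the fibrewise $L^2$ kernels of $D_0$ and $D_0^*$. They take values in $S_+$ and $S_-$ respectively, and have dimension $4k$ [T; AH]. Let $\Pi,\Pi'$ be the fibrewise $L^2$ projections onto them. For large $R_1$, let $P$ be the projection onto $\mathcal K'$ that is orthogonal for $L^2(\{|x|\le R_1\})$.

**Lemma 3.**

*(a) $\Box:\mathcal A^{-7/8}\to\mathcal A^{-23/8}$ is an isomorphism.*

*(b) $\mathcal K$ and $\mathcal K'$ are smooth bundles over $N$ whose smooth sections lie in $\mathcal A^{-15/8}$. On $\mathcal A_+^{-15/8}$ and $\mathcal A_-^{-15/8}$ respectively,*
$$\Pi=1-D_0^*\Box^{-1}D_0,\qquad\Pi'=1-D_0\Box^{-1}D_0^* .$$

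*(c) On each fibre, if $P\zeta=0$ and the left side is finite, then $\int(|\nabla^v\zeta|^2+|\zeta|_\sigma^2)\le C\int|D_0^*\zeta|^2$.*

*Proof.* (a) On a fibre, $\Delta|v|\le|\Box v|$ and $\Delta\langle x\rangle^{-7/8}\ge c\langle x\rangle^{-23/8}$. Exhaustion by Dirichlet problems gives a unique decaying solution of $\Box v=e$. It is $O(\langle x\rangle^{-7/8})$ and has bounded derivatives.

For large $|x|$ the equation decouples up to rapidly decreasing terms. The diagonal part solves a flat Poisson equation, so rescaled interior estimates give its derivative bounds. The off-diagonal part satisfies $(\Delta+\frac12)|v^\perp|\le C_j|x|^{-j}$ for all $j$. By comparison it decreases rapidly, and so do its derivatives.

In local trivialisations over $N$, derivatives of $\Box$ along $N$ map $\mathcal A^\lambda$ to $\mathcal A^{-\infty}$. The resolvent identity then gives the horizontal bounds.

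(b) If $v\in\mathcal A^{-7/8}$ then $v/\langle x\rangle\in L^2$, so integration by parts gives $D_0^*v\perp\mathcal K$. This proves the formula for $\Pi$. By density and constancy of the rank, projections of compactly supported sections give local frames for $\mathcal K$. The argument for $\mathcal K'$ is the same.

(c) The fibrewise version of (2), together with (4) and Hardy's inequality, gives the estimate up to an $L^2$ term on a fixed ball. By Rellich's theorem and compactness of $N$, it remains to show that a solution of $D_0^*\zeta=0$ with finite left side lies in $L^2$. Its off-diagonal part does so by definition. The part $\langle\zeta,\sigma\rangle\in L^6$ solves a flat Dirac equation with right side in $L^1\cap L^2\subset L^{6/5}$, so it lies in $L^2$ by Sobolev duality. ∎

### 2.4 Fueter sections

Let $M_k$ be the hyperkähler moduli space of mass one, charge $k$ monopoles on $\mathbb R^3$, framed by an identification with the Dirac model at infinity [AH]. The frame bundle of $\nu$ and $(\ell,b)$ define an associated bundle $\underline M_k\to N$ with connection. Its vertical tangent spaces are the spaces $\mathcal K$. A section is *Fueter* if $\sum\gamma_i\nabla_i\mathfrak s=0$.

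For a monopole family put
$$\iota_i\mathbb F=\Big(\nabla_i\Phi,\sum_aF_{ia}dx^a\Big),\qquad\mathcal E_1=\sum\gamma_i\,\iota_i\mathbb F .$$
The next lemma is the monopole version of an observation of Haydys [H].

**Lemma 4.** *Every smooth section of $\underline M_k$ is represented by a monopole family. It is Fueter if and only if the family can be chosen with $\mathcal E_1=0$. The linearised Fueter operator is then the Dirac type operator $\mathfrak F=\Pi'D_1:\Gamma(\mathcal K)\to\Gamma(\mathcal K')$.*

*Proof.* For a monopole on $\mathbb R^3$, $\nabla(\Phi/|\Phi|)$ decays exponentially [JT, Ch. IV]. So $|\Phi|$ is harmonic up to an exponentially small error. Outside a ball, a framed monopole has a canonical gauge in which $\Phi$ is diagonal and the diagonal part of $\alpha$ has no radial component. In this gauge $\alpha\in\mathcal A^{-2}$.

The usual chart of $M_k$ at $\mathbb A$ is $\kappa\mapsto\mathbb A+u$, where $u=\kappa-D_0^*\Box^{-1}Q(u,u)$. By the implicit function theorem, $u$ is smooth in $\kappa$ for the norm $\sup\langle x\rangle^{15/8}|u|$. By the proof of Lemma 3(a), the map $u\mapsto D_0^*\Box^{-1}Q(u,u)$ improves both regularity and off-diagonal decay. Hence $u$ is smooth into $\mathcal A^{-15/8}$. Passing to the canonical gauge preserves this class.

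This represents a section locally over $N$. Framed monopoles have no automorphisms, so the local families patch by gauge transformations equal to the identity outside a ball. Choose the horizontal part of the connection to agree with $B_0$ there.

Now $\nabla_i\mathfrak s=\Pi\,\iota_i\mathbb F$, so the Fueter operator is $\Pi'\mathcal E_1$. Adding a horizontal form $a\in\mathcal A_-^{-7/8}$ changes $\mathcal E_1$ by $D_0a$, and Lemma 3(b) gives the equivalence. Differentiating $\Pi'\mathcal E_1$ at a point where $\mathcal E_1=0$ gives $\mathfrak F$. ∎

For $s\in S|_N$ put
$$J(s)=D_0(s\otimes\Phi^\nu)=\sum\gamma_as\otimes\nabla_a\Phi^\nu .$$
Since $\Box\Phi^\nu=0$, we have $J(S_+)\subset\mathcal K$ and $J(S_-)\subset\mathcal K'$. Since $\Phi^\nu-\sigma\in\mathcal A^{-1}$, we also have $\Pi'D_0(w\sigma)=J(w)$ for $w\in W$.

A Fueter section is **regular** if
$$\Gamma(\mathcal K)\oplus W\to\Gamma(\mathcal K'),\qquad(\kappa,w)\mapsto\Pi'\big(D_1\kappa+D_0(w\sigma)\big) \tag{5}$$
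is surjective. In the $G_2$ case this is ordinary unobstructedness. In the Calabi–Yau case it allows the one-dimensional cokernel forced by phase symmetry. By ellipticity, (5) then has a right inverse that gains one Sobolev derivative.

## 3. Solutions to all orders

Fix the data of Theorem A, with $\mathbb A^\nu$ satisfying $\mathcal E_0=\mathcal E_1=0$. Put $\epsilon=1/m$. We seek a mass one monopole for $g_\epsilon=\epsilon^{-2}g$. We regard $S$ as a fixed Euclidean bundle, so its Dirac operator becomes $\epsilon\mathscr D$. Identify $T$ with $\{|x|\le2r_0/\epsilon\}$ by $x\mapsto\exp(\epsilon x)$.

### 3.1 Expansions

Here $O(r^j)$ denotes a smooth coefficient, independent of $\epsilon$, that vanishes to order $j$ on $N$. By the Jacobi equation, a radially parallel $g$-orthonormal frame has the form
$$\tilde e_a=e_a+O(r^2),\qquad\tilde e_i=e_i+\textstyle\sum_jO(r)e_j+O(r^2),$$
where $e_a,e_i$ are the vertical and horizontal frames. The $G_2$-structure is constant in this frame. So for any pair on $\nu$,
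$$\mathcal E=\mathcal E_0+\epsilon\mathcal E_1+O(r^2)\mathbb F_{vv}+\epsilon O(r)\mathbb F_{vh}+\epsilon^2O(1)\mathbb F_{hh}, \tag{6}$$
where $\nabla^v\Phi$ is counted in $\mathbb F_{vv}$ and $\nabla^h\Phi$ in $\mathbb F_{vh}$.

The spin connection differs from the direct sum connection by $O(r)$ and a second fundamental form term. The latter contributes a multiple of $\sum\gamma_i\gamma_j\gamma(\mathrm{II}_{ij})$ to the Dirac operator, and this vanishes because $N$ is minimal. Thus
$$D_{\mathbb A^\nu}=D_0+\epsilon D_1+\mathsf R,\qquad D_{\mathbb A^\nu}^*=D_0^*+\epsilon D_1+\mathsf R, \tag{7}$$
where $\mathsf R=O(r^2)\nabla^v+\epsilon O(r)\nabla^h+\epsilon O(r)$.

From now on, $\mathcal A^\lambda$ also denotes $\epsilon$-dependent families on $T$ obeying the defining bounds uniformly in $\epsilon$. Since $r=\epsilon|x|$, for $j\ge0$ we have
$$\epsilon^j\mathcal A^{\lambda+j}\subset\mathcal A^\lambda,\qquad O(r^j)\mathcal A^\lambda\subset\epsilon^j\mathcal A^{\lambda+j},\qquad\mathsf R\,\mathcal A^\lambda\subset\epsilon^2\mathcal A^{\lambda+1}. \tag{8}$$
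A diagonal section supported in $\{|x|\ge R_0\}$ lies in $\mathcal A^\lambda$ exactly when it is $\epsilon^{-\lambda}O_c(r^\lambda)$.

### 3.2 The first approximation

Let $\chi(r)$ equal $1$ for $r\le r_0/2$ and $0$ for $r\ge r_0$. Glue $E^\nu$ to $\mathbb R\oplus\mathcal L$ to obtain a bundle $E$ on $X$, and extend $\sigma$ by $\mathbf 1$. The rescaled Dirac monopole is $\mathbb B=(B,(1+\epsilon G)\mathbf 1)$. Define $\mathbb A^0=\mathbb B$ outside $T$, and on $T$ put
$$\mathbb A^0=\mathbb A^\nu+U^0,\qquad U^0=\epsilon q\sigma-(1-\chi)\alpha .$$
Thus $\mathbb A^0=\mathbb B+\chi\alpha$ for $|x|\ge2R_0$. As a section of $S\otimes E$, $\alpha$ lies in $\mathcal A_+^{-15/8}+\epsilon\mathcal A^{-7/8}$. Hence $(1-\chi)\alpha\in\epsilon^2\mathcal A^{1/8}$, and
$$U^0\in\epsilon^{3/4}\mathcal A_+^0+\epsilon^{7/4}\mathcal A_-^1\subset\epsilon^{3/4}\mathcal A^0. \tag{9}$$
Put $D=D_{\mathbb A^0}$ and $\mathcal P(U)=\mathcal E(\mathbb A^0)+DU+Q(U,U)$. We want to solve $\mathcal P(U)=0$.

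We use two classes of families of sections on $X$.

- *Errors.* A family in $\mathcal R^p$ is supported in $\{r\le r_0\}$ and lies in $\epsilon^p\mathcal A_+^{-\infty}+\epsilon^{p+1}\mathcal A_-^{-\infty}$.
- *Corrections.* A family in $\mathcal T^p$ lies in $\epsilon^p\mathcal A_+^{-1}+\epsilon^{p+1}\mathcal A_-^0$ on $T$. On $\{r\ge r_0\}$ it equals $\epsilon^{p+1}(w+u')\mathbf 1$, with $w$ bounded in $W$ and $u'$ bounded in every $W^{j,2}(g)$.

Because brackets respect the grading and vanish on pairs of diagonal sections,
$$\{\mathcal T^p,\mathcal T^{p'}\}\subset\mathcal R^{p+p'}. \tag{10}$$

**Lemma 5.** *$\mathcal E(\mathbb A^0)$ is supported in $\{r\le r_0\}$ and lies in $\mathcal R^{3/4}+\epsilon^2\mathcal A^{-7/8}$.*

*Proof.* On $\{|x|\le3R_0\}$, (6) gives $\mathcal E(\mathbb A^\nu)=O(\epsilon^2)$. By (7) and (9), adding $U^0$ contributes $O(\epsilon^{3/4})$ in $S_+$ and $O(\epsilon^{7/4})$ in $S_-$.

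On $\{|x|\ge2R_0\}$ we have $\mathcal E(\mathbb B)=0$, so
$$\mathcal E(\mathbb B+\alpha)=\big[\mathcal E(\mathbb B_0+\alpha)-\mathcal E(\mathbb B_0)\big]+2Q(\epsilon q\mathbf 1,\alpha).$$
The last term obeys the bounds defining $\mathcal R^{3/4}$. Both pairs in the square bracket satisfy $\mathcal E_0=\mathcal E_1=0$. Their components $\mathbb F_{vv},\mathbb F_{vh},\mathbb F_{hh}$ differ by elements of $\mathcal A^{-23/8},\mathcal A^{-15/8},\mathcal A^{-7/8}$ respectively. By (6), the square bracket lies in $\epsilon^2\mathcal A^{-7/8}$. Replacing $\alpha$ by $\chi\alpha$ adds a term of the same class. ∎

### 3.3 Improving the error

**Lemma 6.** *If $e\in\epsilon^{p+2}\mathcal A^{-7/8}$ is supported in $\{r\le r_0\}$, there is $u\in\mathcal T^{p+3/4}$ with $Du-e\in\mathcal R^{p+3/4}$.*

*Proof.* By (8), $e\in\epsilon^{p+7/4}\mathcal A^{-9/8}$. Solve $\epsilon\mathscr Du^\circ=\langle e,\sigma\rangle$ by Lemma 1, and put $u=u^\circ\sigma$. Then $u\in\epsilon^{p+7/4}\mathcal A^{-1/8}$ on $T$, and $u\in\mathcal T^{p+3/4}$. Moreover
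$$Du-e=(\langle e,\sigma\rangle\sigma-e)+\sum\gamma_\alpha u^\circ\otimes\nabla_\alpha\sigma+u^\circ\otimes[\Phi^0,\sigma].$$
Each term is supported in $\{r\le r_0\}$ and lies in $\epsilon^{p+7/4}\mathcal A^{-\infty}$, hence in $\mathcal R^{p+3/4}$. ∎

**Lemma 7.** *For $e\in\mathcal R^p$ there is $u\in\mathcal T^p$ with $Du-e\in\mathcal R^{p+3/4}$.*

*Proof.* Write $e=\epsilon^pe_++\epsilon^{p+1}e_-$, and extend $e_\pm$ by zero to $\nu$. Put $v_+=D_0^*\Box^{-1}e_++\kappa$. By regularity we can choose $(\kappa,w)\in\Gamma(\mathcal K)\oplus W$ so that $\Pi'$ annihilates $e_--D_1v_+-D_0(w\sigma)$. Lemma 3(b) then gives $v_-$ with
$$D_0v_+=e_+,\qquad D_0v_-+D_1v_++D_0(w\sigma)=e_-,$$
where $v_+\in\mathcal A_+^{-15/8}$ and $v_-\in\mathcal A_-^{-7/8}$. Set
$$u_1=\chi(\epsilon^pv_++\epsilon^{p+1}v_-)+\epsilon^{p+1}w\sigma\in\mathcal T^p .$$

We expand $Du_1-e$ using (7). The term $\epsilon^{p+2}\chi D_1v_-$, the terms from $\mathsf Rv_\pm$, and the cutoff errors lie in $\epsilon^{p+2}\mathcal A^{-7/8}$ by (8). The brackets of $U^0$ with the $v_\pm$ terms lie in $\mathcal R^{p+3/4}$ by (9). Since $w$ is parallel, $D(w\sigma)$ involves only $\nabla\sigma$ and $[\Phi^0,\sigma]$. It is therefore supported in $\{r\le r_0\}$, and
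$$D(w\sigma)-D_0(w\sigma)\in\epsilon^{3/4}\mathcal A^{-\infty}. \tag{11}$$
Thus $Du_1-e\in\mathcal R^{p+3/4}+\epsilon^{p+2}\mathcal A^{-7/8}$, with support in $\{r\le r_0\}$. Lemma 6 finishes the proof. ∎

**Proposition 8.** *For every $p$ there is $U\in\mathcal T^{3/4}$ with $\mathcal P(U)\in\mathcal R^p$.*

*Proof.* Lemmas 5 and 6 and (10) give the case $p=3/4$. Suppose $\mathcal P(U)\in\mathcal R^p$ with $p\ge3/4$. Apply Lemma 7 to $-\mathcal P(U)$ to obtain $u\in\mathcal T^p$. By (10),
$$\mathcal P(U+u)=\mathcal P(U)+Du+Q(2U+u,u)\in\mathcal R^{p+3/4}.\qquad∎$$

## 4. The linear estimate

Fix $U\in\mathcal T^{3/4}$ and put $D_U=D+2Q(U,\cdot)$. Note that $U$ obeys the bounds (9). Norms now use $g_\epsilon$, $A^0$ and the measure $\epsilon^4\mathrm{vol}_{g_\epsilon}$, which on $T$ equals $(1+O(r))\,dx\,\mathrm{vol}_N$. Define
$$\|\xi\|_{\mathcal H}^2=\|\nabla\xi\|^2+\|[\sigma,\xi]\|^2,\qquad\mathcal N(\xi)=\|D_U^*\xi\|+\sup_{w\in W,\,|w|\le1}|\langle D_U(w\sigma),\xi\rangle| .$$

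**Proposition 9.** *For small $\epsilon$ and all $\xi\in C_c^\infty(S\otimes E)$, we have $\|\xi\|_{\mathcal H}\le C\epsilon^{-1}\mathcal N(\xi)$.*

*Proof.* **Step 1: reduction to the core.** By (1), $\int_T|\xi|_\sigma^2\le C\|\xi\|_{\mathcal H}^2$. On $T$, both $\Phi^0-\sigma$ and $\mathbb F(\mathbb A^0)$ lie in $\mathcal A^{-3/4}$. Outside $T$ they are diagonal and $O(\epsilon)$. So (2) and (4) give
$$\big|\|D^*\xi\|^2-\|\xi\|_{\mathcal H}^2\big|\le C\int_T\langle x\rangle^{-3/4}|\xi|_\sigma^2+C\epsilon\|\xi\|_{\mathcal H}^2 .$$
Also $\|D_U^*\xi-D^*\xi\|\le C\epsilon^{3/4}\|\xi\|_{\mathcal H}$. For a fixed large $R_1$ it follows that
$$\|\xi\|_{\mathcal H}\le C\|D_U^*\xi\|+C\|\xi\|_{L^2(|x|\le R_1)}. \tag{12}$$

Put $\eta=P\xi\in\Gamma(\mathcal K')$ and write $\|\eta\|$ for its $L^2$ norm on $\nu$. Put
$$Z=\|(\xi-\eta)/\langle x\rangle\|_{L^2(T)} .$$
By (12), it suffices to bound $Z$ and $\|\eta\|$.

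**Step 2: an inner estimate.** Choose a logarithmic cutoff $\beta$ equal to $1$ for $|x|\le\epsilon^{-2/3}$ and to $0$ for $|x|\ge\epsilon^{-3/4}$, with $|d\beta|\le C/(|x||\log\epsilon|)$. Regard $\xi_1=\beta\xi$ and $\zeta=\xi_1-\eta$ as sections on $\nu$, and in this step use the measure $dx\,\mathrm{vol}_N$. Then $P\zeta=0$. Set
$$V^2=\int\big(|\nabla^v\zeta|^2+|\zeta|_\sigma^2\big),\qquad\Theta^2=\epsilon^2\int\langle x\rangle^2\big(|\nabla^v\xi_1|^2+|\xi_1|_\sigma^2\big).$$
The support of $\xi_1$ and Lemma 3(b) give $\Theta\le C\epsilon^{1/4}V+C\epsilon\|\eta\|$.

We expand $\|(D_0^*+\epsilon D_1)\xi_1\|^2$ into three terms.

- By Lemma 3(c), $\|D_0^*\xi_1\|^2=\|D_0^*\zeta\|^2\ge cV^2$.
- We have $D_1^2=(\nabla^h)^*\nabla^h+O(1)+O(|x|)\nabla^v$. Hence $\epsilon^2\|D_1\xi_1\|^2\ge\epsilon^2\|\nabla^h\xi_1\|^2-C\Theta^2$.
- The cross term is $\epsilon\langle(D_1D_0^*+D_0D_1)\xi_1,\xi_1\rangle$, where
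$$D_1D_0^*+D_0D_1=\sum\gamma_i\gamma_a\operatorname{ad}F_{ia}-\sum\gamma_i\operatorname{ad}\nabla_i\Phi^\nu .$$
This operator reverses the grading, so it does not pair $\eta$ with itself. By (4), the cross term is at most $C\epsilon V(V+\|\eta\|)$ in absolute value.

Together these give
$$V+\epsilon\|\nabla^h\xi_1\|\le C\|(D_0^*+\epsilon D_1)\xi_1\|+C\epsilon\|\eta\| .$$
On the support of $\xi_1$ we have $r\le\epsilon^{1/4}$. So (7), (9) and (4) give
$$\|(D_U^*-D_0^*-\epsilon D_1)\xi_1\|\le C\epsilon^{1/4}\big(\epsilon\|\nabla^h\xi_1\|+\Theta\big)+C\epsilon^{3/4}(V+\|\eta\|).$$
Absorbing the small terms, we obtain
$$V\le C\|D_U^*\xi_1\|+C\epsilon^{3/4}\|\eta\|. \tag{13}$$

**Step 3: removing the cutoff.** On $T$ we have $\xi-\eta=\zeta+(1-\beta)\xi$. Estimate the first term by (13). Estimate the second by (12), noting that it vanishes for $|x|\le R_1$. The commutators with $\beta$ are bounded by
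$$\||d\beta|\,\xi\|\le CZ/|\log\epsilon|+C\epsilon^{11/12}\|\eta\|,$$
because $\int_{|x|\ge\epsilon^{-2/3}}|x|^{-23/4}dx=C\epsilon^{11/6}$. Absorbing the $Z$ term gives
$$Z\le C\|D_U^*\xi\|+C\epsilon^{3/4}\|\eta\|. \tag{14}$$

**Step 4: estimating $\eta$ by duality.** By regularity, choose $(\kappa,w)$ so that $\hat\eta=D_1\kappa+D_0(w\sigma)$ satisfies $\Pi'\hat\eta=\eta$. We may arrange that the function $\lambda=|\kappa|+|\nabla\kappa|+|w|$ on $N$ has $\|\lambda\|_{L^2}\le C\|\eta\|$. Note that $|\hat\eta|\le C\lambda\langle x\rangle^{-15/8}$.

Put $u=\chi\kappa+\epsilon w\sigma$. Then $D_Uu$ is supported in $T$. By (7), (9) and (11), on $T$ we have $D_Uu=\epsilon\hat\eta+e_++e'$, where $e_+$ takes values in $S_+$ and
$$|e_+|\le C\epsilon^{3/4}\lambda\langle x\rangle^{-4},\qquad|e'|\le C\lambda\big(\epsilon^2\langle x\rangle^{-7/8}+\epsilon^{7/4}\langle x\rangle^{-4}\big).$$
The term $e_+$ is pointwise orthogonal to $\eta$. Truncation to $T$ and the change of measure alter $\langle\hat\eta,\eta\rangle=\|\eta\|^2$ by $O(\epsilon^{3/4})\|\eta\|^2$. Integrating the bounds over $|x|\le2r_0/\epsilon$ gives
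$$\langle D_Uu,\eta\rangle_T=\epsilon(1+o(1))\|\eta\|^2,\qquad\|\langle x\rangle D_Uu\|\le C\epsilon^{3/8}\|\eta\| .$$
On the other hand,
$$\langle D_Uu,\xi\rangle=\langle\chi\kappa,D_U^*\xi\rangle+\epsilon\langle D_U(w\sigma),\xi\rangle\le C\|\eta\|\,\mathcal N(\xi).$$
Writing $\xi=\eta+(\xi-\eta)$ and using (14), we conclude that
$$\epsilon\|\eta\|\le C\mathcal N(\xi)+C\epsilon^{3/8}Z\le C\mathcal N(\xi)+C\epsilon^{9/8}\|\eta\| .$$
Hence $\|\eta\|\le C\epsilon^{-1}\mathcal N(\xi)$. Now (14) and (12) finish the proof. ∎

## 5. Proof of Theorem A

**Existence.** Fix $j\ge4$, and take $U$ from Proposition 8 with $p$ large. Let
$$\mathcal X=\{u+w\sigma:\ u\in W^{j+1,2},\ w\in W\},\qquad\mathcal Y=W^{j,2}\cap\mathcal H^*,$$
where $\mathcal X$ has the sum norm. Below, $c$ is an absolute exponent.

For $e\in\mathcal Y$, Proposition 9 and the Riesz theorem give $(u,w)\in L^2\oplus W$, linear in $e$, with
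$$D_U(u+w\sigma)=e,\qquad\|u\|+|w|\le C\epsilon^{-1}\|e\|_{\mathcal H^*} .$$
The metric $g_\epsilon$ has uniformly bounded geometry, and $F_{A^0}$, $\Phi^0$ and $U$ are uniformly bounded with all derivatives. Interior elliptic estimates therefore give a right inverse $\mathsf G:\mathcal Y\to\mathcal X$ of $D_U$ with norm at most $C\epsilon^{-c}$.

The map $Q:\mathcal X\times\mathcal X\to\mathcal Y$ also has norm at most $C\epsilon^{-c}$. Indeed, $W^{j,2}$ is an algebra. A product of two $W^{j,2}$ sections lies in $L^1\cap L^2$, hence in $\mathcal H^*$ by (1). Finally, $Q(w\sigma,w'\sigma)=0$ and $|\langle Q(w\sigma,u),\xi\rangle|\le C|w|\|u\|\|[\sigma,\xi]\|$.

We have $\|\mathcal P(U)\|_{\mathcal Y}\le C\epsilon^{p-c}$. For $p>4c$ and small $\epsilon$, the map
$$u\mapsto-\mathsf G\big(\mathcal P(U)+Q(u,u)\big)$$
is therefore a contraction on a ball of radius $C\epsilon^{p-2c}$ in $\mathcal X$. Its fixed point satisfies $\mathcal P(U+u)=0$ and is smooth by elliptic regularity. Thus $(A,\Phi)=\mathbb A^0+U+u$ is a monopole for $g_\epsilon$, with $|\Phi|\to1$ at infinity. Put $(A_m,\Phi_m)=(A,m\Phi)$.

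**Convergence.** By increasing $j$ and $p$, we make $u$ smaller than any given power of $\epsilon$ in any given $C^l$ norm.

The bounds (9), for $U^0$ and $U$, give conclusion 1 and locate the zeros. On compact sets away from $N$ we have $\chi\alpha+U=O(\epsilon^{7/4})=o(\epsilon)$, which gives conclusion 2. On $T$,
$$\nabla\Phi=\nabla^v\Phi^\nu+O(\epsilon^{3/4}\langle x\rangle^{-1}),$$
and the error tends to zero in $L^2(T)$. Since $\int_{\mathbb R^3}|\nabla^v\Phi^\nu|^2=4\pi k$, conclusion 3 follows. Letting $j,p\to\infty$ sufficiently slowly as $\epsilon\to0$ gives convergence in $C^\infty_{\rm loc}$.

If $A$ were reducible along a sequence $\epsilon\to0$, the limiting monopole on a fibre would have a parallel unit section $s$. Its curvature would be parallel to $s$. The function $\langle\Phi^\nu,s\rangle$ would be bounded and harmonic, hence constant. The Bogomolny equation would then force the curvature to vanish, contradicting $k\ge1$.

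**The Calabi–Yau case.** We must show that the component $\Psi=A(\partial_t)$ vanishes. By (3), both $\Psi$ and $\Phi$ are annihilated by $\nabla^*\nabla-(\operatorname{ad}\Phi)^2$. By construction, $\Psi-\tau\Phi\to0$ at infinity for some constant $\tau$. The maximum principle gives $\Psi=\tau\Phi$, so $F(\cdot,\partial_t)=\tau\nabla\Phi$.

On $\{r\ge r_0\}$ put $\hat\Phi=\Phi/|\Phi|$. Then $\nabla\hat\Phi\in L^2$, and
$$\langle\hat\Phi,F\rangle=f'+O(|\nabla\hat\Phi|^2),$$
where $f'$ is the curvature form of $\hat\Phi^\perp$, which is closed.

Let $\vartheta_R$ be compactly supported cutoffs equal to $1$ on $\{r\le R\}$, with uniformly bounded gradient. Monopoles satisfy the algebraic identity $*F=\nabla\Phi\wedge\psi-F\wedge\varphi$. Pair it with $\hat\Phi$, wedge with $dt\wedge d\vartheta_R$, and integrate.

The term containing $d|\Phi|\wedge\psi$ vanishes by Stokes' theorem. The term containing $f'\wedge\varphi$ equals $\pm\int_{\partial T}f'\wedge\varphi\wedge dt$. This vanishes too, because $\varphi|_N=0$ makes $\varphi$ exact on $T$. Therefore
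$$|\tau|\,\Big|\int\langle d|\Phi|,d\vartheta_R\rangle\Big|\le C\int_{r\ge R}|\nabla\hat\Phi|^2\longrightarrow0 .$$
The function $|\Phi|$ is subharmonic. It is not harmonic, since it is nonconstant and tends to $1$ at infinity. So the integral on the left is bounded away from zero, and $\tau=0$.

**Decay on AC manifolds.** Take the Dirac monopole of Proposition 2. Outside $T$ the solution is $\mathbb B+u$, where now $u\in W^{j+1,2}$ is uniformly small and solves $D_{\mathbb B}u+Q(u,u)=0$.

The Weitzenböck formula gives $\|D_{\mathbb B}\xi\|\ge\frac12\|\xi\|$ for off-diagonal $\xi$ supported outside $T$. Apply this to a cutoff of $e^{\delta\min(\rho,R)}u^\perp$, with $\delta$ small, and let $R\to\infty$. With interior estimates, this shows that $u^\perp$ decays exponentially.

The diagonal part is then an $L^2$ solution of a Dirac equation with exponentially small right side. Rescaled interior estimates give $\nabla^lu=O(\rho^{-n/2-l})$. Hence $F=O(\rho^{-2})$ and $\nabla\Phi\in L^2$. ∎

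## 6. Proof of Theorem B

Let $\mathscr D_N=\sum\gamma_i\nabla_i:\Gamma(N,S_+)\to\Gamma(N,S_-)$. Under $\nu\cong\Lambda^2_+T^*N$, its adjoint is $d^*\oplus d^+$ up to constants. So its cokernel is the space of harmonic 1-forms.

**Lemma 10.** *Assume that $\ell$ is trivial and that $b_1(N)=0$, or $b_1(L)=0$ in the Calabi–Yau case. Suppose there is a monopole family with $\mathbb F_{vh}=0$ for the trivial connection on $\ell$. Then for every connection $b$ on $\ell$, a fibrewise translate of this family represents a Fueter section with the same operator $\mathfrak F$.*

*Proof.* Write $b=d-ic$ and solve $\mathscr D_N(\theta,v)=c$. Since $\mathscr D_N(\theta,0)=-d\theta$, a change of trivialisation makes $\theta=0$.

Pull the family back by $x\mapsto x+v$, and add $c\otimes\Phi$ to the connection. For large $|x|$, identify $(x+v)^\perp$ with $x^\perp$ by the shortest rotation. The result is a monopole family for $b$, and a direct computation gives $\iota_i\mathbb F=J(c_i,\nabla_iv)$. Since $\gamma_iJ=-J\gamma_i$,
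$$\mathcal E_1=J\big(c-\mathscr D_N(0,v)\big)=0 .$$

The derivative $\nabla_i$ has changed by $\nabla_{\nabla_iv}+c_i\operatorname{ad}\Phi$. For $\kappa\in\mathcal K$ we have $\nabla_a\kappa=-\frac12D_0^*\gamma_a\kappa$ and $[\Phi,\kappa]=-\frac12D_0^*\kappa$. Both are orthogonal to $\mathcal K$, so $\mathfrak F$ is unchanged. ∎

In the setting of Theorem B, let $\mathcal L$ be the orthogonal complement of the given section away from $N$. Near $N$ it is isomorphic to $H$. Proposition 2 therefore gives a Dirac monopole with $k=1$ and $\ell$ trivial.

The Prasad–Sommerfield monopole, with Higgs field $(\coth|x|-1/|x|)\,x/|x|$, is $SO(3)$-equivariant. It defines a family on $\pi^*\nu$ with $\mathbb F_{vh}=0$. For $k=1$, the map $J:S\to\mathcal K\oplus\mathcal K'$ is an isomorphism, and $\mathfrak FJ=-J\mathscr D_N$.

By the topological hypothesis, the harmonic 1-forms on $N$ are exactly $W$. So Lemma 10 supplies a regular Fueter section, and Theorem A applies. The glued bundle is isomorphic to $E$. The limiting Higgs field vanishes transversely and exactly on $\{x=-v\}$, so conclusions 1 and 3 give the assertion about zeros. ∎

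## 7. Proof of Theorem C

### (a) Smoothings of toric cones

**The metrics.** Choose primitive, pairwise non-parallel vectors $u_1,\dots,u_d\in\mathbb Z^2$. Let $\Gamma$ be the kernel of the homomorphism $(\mathbb C^*)^d\to(\mathbb C^*)^2$ that they define. For $a\in\mathbb C^d$ put
$$Y_a=\{(x,y,z)\in\mathbb C^{2d+1}:\ x_iy_i=z-a_i\text{ for all }i\}/\!/\Gamma,$$
where the $i$th factor $\mathbb C^*$ acts on $(x_i,y_i)$ with weights $(1,-1)$. This is one of Altmann's deformations [Al].

The variety $Y_0$ is the Gorenstein toric cone over the $2d$-gon $\sum[0,u_i]$. Its singularity is isolated and its link has $b_2=2d-3$. By [FOW] it has a toric Calabi–Yau cone metric.

For distinct $a_i$, the group $\Gamma$ acts freely and $Y_a$ is smooth. It has a residual $(\mathbb C^*)^2$-action and an invariant volume form $\Omega=dz\wedge d\log w_1\wedge d\log w_2$, where $w_1,w_2$ are monomial torus coordinates.

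The dilations of the cone extend to $\bigcup_{s\ge0}Y_{sa}$, with $z$ and $s$ of weight $3$. Choose a smooth $T^2$-equivariant family of embeddings $\iota_s$ of the link into $Y_{sa}$, for small $s$, extending the inclusion. Then $(\rho,p)\mapsto\rho\cdot\iota_{\rho^{-3}}(p)$ identifies the ends of $Y_0$ and $Y_a$. Under this identification the volume forms differ by $O(\rho^{-3})$ with derivatives.

Under this decay condition, Conlon and Hein [CH, §1.2 and Theorem 2.4] give a unique Ricci-flat Kähler form in the zero class that is asymptotic to the cone metric. By uniqueness it is $T^2$-invariant. Let $\mu$ be a moment map. The map $(\mu,z)$ is proper, because on the cone it vanishes only at the vertex.

**The submanifolds.** We use the construction of Gross [Gr]. Suppose no three $a_i$ are collinear, and fix $i\ne j$. The circle generated by $u_i$ fixes the curve $F_i=\{x_i=y_i=0\}\cong\mathbb C^*$. Normalise $\mu$ so that $\langle\mu,u_i\rangle=0$ on $F_i$ and $\langle\mu,u_j\rangle=0$ on $F_j$. After an affine change of $z$, assume that $a_i<a_j$ are real. Set
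$$L=\{\mu=0,\ z\in[a_i,a_j]\}.$$

The fibre of $z$ over an interior point of the segment is a free $(\mathbb C^*)^2$-orbit. By properness, $\mu$ identifies its quotient by $T^2$ with $\mathbb R^2$. So $L$ meets this fibre in one torus. Similarly, $L$ meets the end fibres in circles in $F_i$ and $F_j$.

The function $\operatorname{Re}z$ is Morse–Bott of index two along these curves, and its gradient flow preserves $\mu$ and $\operatorname{Im}z$. Near each circle, $L$ is therefore the unstable or stable manifold of that circle, a smooth solid torus. Thus $L$ is the lens space with meridians $u_i,u_j$, and every lens space arises in this way. It is Lagrangian since $\mu$ is constant on it, and $\Omega|_L$ has constant phase.

**The bundle.** Choose $\xi\in\mathbb R^2$ parallel to no $u_l$. The corresponding Killing field has no zeros on $Y_a$ or on the link, so its norm is bounded below. The gradient flow of $\langle\mu,\xi\rangle$ is part of the $(\mathbb C^*)^2$-action, so it is complete. It therefore embeds $L\times\mathbb R$ properly in $Y_a$.

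This oriented codimension two submanifold is the transverse zero set of a section $\varsigma$ of a complex line bundle $\Lambda$. The section $(\langle\mu,\xi\rangle,\varsigma)$ of $\mathbb R\oplus\Lambda$ vanishes transversely and exactly on $L$. So Theorem B applies. ∎

### (b) All charges

The submanifold $N\subset X=\mathbb R_s\times Y$ is coassociative, with $\nu=\mathbb R\oplus K_N$ and $b_1(N)=0$.

**The Dirac monopole.** Let $\varsigma$ be the defining section of $\Lambda=\mathcal O_Y(N)$, normalised to have length one outside a compact set. Let $\vartheta\ge0$ be a compactly supported function on $Y$ equal to $1$ near $N$. Let $\mathcal L$ be the $k$th power of $(\vartheta s,\varsigma)^\perp\subset\mathbb R\oplus\Lambda$. It is $H^k$ near $N$ and is trivialised over the end of $Y$. For $\pm s\ge1$ it is $\Lambda^{\pm k}$, compatibly with this trivialisation.

Solving a Poisson equation with compactly supported right side gives a Hermitian Yang–Mills connection on $\Lambda$ that is trivial up to $O(\rho^{-4})$. Use its powers for $|s|\ge1$, use $(B_0,-k/r)$ near $N$, and interpolate.

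Away from $N$, the error is supported in $\{|s|\le1\}$ and is $O(\rho^{-4})$ with derivatives. It therefore lies in $L^{14/9}$ and in every $W^{j,2}$. The manifold $X$ is Ricci-flat with Euclidean volume growth, so it satisfies the Euclidean Sobolev inequality. Using this in place of (1), the proof of Lemma 1 removes the error. We obtain a Dirac monopole with $\ell$ trivial.

**The Fueter section.** For every $k$ there is an axially symmetric charge $k$ monopole, invariant up to gauge under $O(2)\subset SO(3)$ [MS, Ch. 8]. This group acts on its framings through a homomorphism $O(2)\to U(1)$, which must be trivial on $SO(2)$. Since $\nu$ has holonomy in $SO(2)$, we obtain a family with $\mathbb F_{vh}=0$.

The Clifford module $\mathcal K\oplus\mathcal K'$ is associated to the unitary frame bundle of $N$, and $SU(2)\subset U(2)$ acts trivially on $\nu$ and $\mathcal K$. Hence the complexification of $\mathfrak F$ is a multiple of
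$$\bar\partial+\bar\partial^*:\Omega^{0,\mathrm{even}}(V)\to\Omega^{0,1}(V),$$
where $V$ is a sum of powers of $K_N$. On a del Pezzo surface, $H^1(N,K_N^l)=0$ for every $l\in\mathbb Z$, by Kodaira vanishing and Serre duality. So $\mathfrak F$ is surjective, and Lemma 10 gives a regular Fueter section. ∎
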